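\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\La{\Lambda}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cH{{\mathcal H}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\cU{{\mathcal U}}
\def\Fix{\operatorname{Fix}}
\def\tr{\operatorname{tr}}
\def\dist{\operatorname{dist}}
\def\Homeo{\operatorname{Homeo}(M)}
\def\diff{\operatorname{Diff}^1(M)}
\def\diffv{\operatorname{Diff}^1_{\rm vol}(M)}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{clai}[lemm]{Claim}
\newtheorem{defi}[lemm]{Definition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{ques}{Question}

\begin{document}

\title[Topological centralizers of generic diffeomorphisms]
{Topological centralizers of generic diffeomorphisms:\\
non-hyperbolicity, replication, and rigidity}
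\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A homeomorphism that commutes with a $C^1$-generic diffeomorphism is shown to preserve every non-hyperbolic homoclinic class and to act on it as a power of the diffeomorphism. In particular, a generic volume-preserving diffeomorphism of a closed connected manifold of dimension at least two is either Anosov or commutes with no homeomorphism other than its own powers. The same holds for generic transitive diffeomorphisms. This settles the topological version of Smale's centralizer problem for these systems. On tori the two alternatives exclude each other.

The proof replicates a periodic orbit with a prescribed itinerary until its copies outnumber all the other periodic points of that period. A commuting homeomorphism must then send one copy to another.
\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

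The symmetries of a diffeomorphism $f$ of a closed manifold $M$ form two natural groups.

\smallskip

\noindent $\bullet$ {\bf The smooth centralizer} consists of the diffeomorphisms that commute with $f$. Its elements preserve the multipliers of periodic orbits.

\smallskip

\noindent $\bullet$ {\bf The topological centralizer} consists of the homeomorphisms that commute with $f$. It is an invariant of topological conjugacy, and it measures the non-uniqueness of a conjugacy between $f$ and another system.

\smallskip

Either group is called \emph{trivial} when it reduces to $\langle f\rangle=\{f^j : j\in\ZZ\}$. Smale's twelfth problem \cite{Sm} asks whether every diffeomorphism can be approximated by one with trivial smooth centralizer. Positive answers were given by Kopell on the circle \cite{Ko} and by Palis and Yoccoz for large classes of hyperbolic systems \cite{PY}. In the $C^1$-topology the problem was solved by Bonatti, Crovisier and Wilkinson \cite{BCW}, whose argument rests on the growth and the distortion of derivatives.

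A homeomorphism need not respect such quantities, and the topological centralizer is robustly non-trivial for many hyperbolic systems. The homeomorphisms of a horseshoe that commute with the dynamics form a group containing every finite group \cite{He,BLR}. Each Anosov diffeomorphism of a torus commutes with a non-trivial continuous involution, see Section~\ref{ss.examples}. The positive results that we know of concern hyperbolic or expansive systems: the topological centralizer of an expansive homeomorphism is discrete \cite{Wal}, and Rocha \cite{Roc} studied it for a class of Anosov diffeomorphisms of the two-torus. The following form of Smale's problem is therefore left open by these works.

\begin{ques}\label{q.main}
Does a $C^1$-generic transitive or volume-preserving diffeomorphism that is not Anosov have trivial topological centralizer?
\end{ques}

We give a positive answer in every dimension $d\ge 2$.

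\subsection{Informal description of the results}

\noindent {\bf A)} \emph{Where is a continuous symmetry forced to be trivial?} Theorem~\ref{t.class} shows that this happens on every non-hyperbolic homoclinic class of a generic diffeomorphism. No domination or isolation of the class is required.

\smallskip

\noindent {\bf B)} \emph{Are there symmetries of a class that do not extend to the manifold?} If the class is isolated and non-hyperbolic, there are none. Moreover, the system contains no second copy of the class, see Corollary~\ref{c.class}.

\smallskip

\noindent {\bf C)} \emph{Can one gain symmetries by iterating or by reversing time?} Theorem~\ref{t.global} answers Question~\ref{q.main} and shows that this is impossible as well.

\subsection{Basic definitions}\label{ss.basic}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d\ge2$. We write $\diff$ for its space of $C^1$-diffeomorphisms and $\diffv$ for the subspace of those that preserve a given smooth volume. Both carry the $C^1$-topology. The letter $\cD$ stands for either of these two Baire spaces. A property is \emph{generic} if it holds on a residual subset.

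The least period of a periodic point $p$, or of its orbit $P$, is denoted by $\pi(p)$ or $\pi(P)$. Its \emph{exponents} are the numbers $\pi(p)^{-1}\log|\lambda|$, where $\lambda$ is an eigenvalue of $Df^{\pi(p)}(p)$. The \emph{index} of a hyperbolic periodic orbit is its stable dimension. Two hyperbolic periodic orbits are \emph{homoclinically related} if the stable manifold of each meets the unstable manifold of the other transversely. The \emph{homoclinic class} $H(p)$ is the closure of the set of transverse intersections of $W^s(P)$ and $W^u(P)$. It is \emph{isolated} if it contains every periodic orbit that lies in some fixed neighborhood of it.

We also use the set $\cH(p)$ of points $z\neq p$ at which the stable and unstable manifolds of the \emph{point} $p$ meet transversely. Such a point is not periodic, and $\dist(f^tz,f^tp)\to0$ as $t\to\pm\infty$.

An invariant compact set is \emph{locally maximal} if it has a neighborhood containing no other full orbit. A \emph{basic set} is a transitive, locally maximal hyperbolic set. A fixed point $x$ of $g^N$ is \emph{non-degenerate} if $1$ is not an eigenvalue of $Dg^N(x)$.

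\subsection{Rigidity of non-hyperbolic homoclinic classes}

\begin{theo}\label{t.class}
Let $f$ be generic in $\diff$ and let $H$ be a homoclinic class of $f$ that is not hyperbolic. Let $Z$ be a compact $f$-invariant set that contains $H$ and all the periodic orbits lying in some neighborhood of $H$. Consider a continuous injective map $h\colon Z\to M$ and non-zero integers $a,b$ such that
\begin{equation}\label{e.commute}
h\circ f^a=f^b\circ h\quad\text{on } Z.
\end{equation}
Then $a=b$, and $H$ is a finite union of closed sets on each of which $h$ coincides with a power of $f$. If $a=1$, then $h$ coincides with a single power of $f$ on $H$.
\end{theo}

The residual set does not depend on $H$, $Z$ or $h$. Taking $Z=M$ and $Z=H$ gives the following statement.

\begin{coro}\label{c.class}
Let $f$ be generic in $\diff$ and let $H$ be a non-hyperbolic homoclinic class of $f$.
\begin{enumerate}
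\item Every homeomorphism of $M$ that commutes with $f$ preserves $H$ and acts on it as a power of $f$.
\item If $H$ is isolated, then the only homeomorphisms of $H$ that commute with $f|_H$ are its powers. Moreover, $f|_H$ is conjugate neither to its inverse nor to the restriction of $f$ to any other compact invariant set.
\end{enumerate}
\end{coro}

\subsection{Transitive and conservative diffeomorphisms}

\begin{theo}\label{t.global}
Let $f$ be either a generic element of $\diffv$, or a generic element of $\diff$ that is transitive. Assume that $f$ is not Anosov. If $h\in\Homeo$ satisfies $hf^ah^{-1}=f^b$ for some non-zero integers $a,b$, then $a=b$ and $h\in\langle f\rangle$.

In particular, the topological centralizer of every non-zero power of $f$ is $\langle f\rangle$.
\end{theo}

\begin{coro}\label{c.global}
A diffeomorphism $f$ as in Theorem~\ref{t.global} has no root of order $k\ge2$ in $\Homeo$, does not embed in a continuous flow, and is not topologically conjugate to its inverse. The only virtually nilpotent subgroup of $\Homeo$ that contains $f$ is $\langle f\rangle$.
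\end{coro}

All the results concern the $C^1$-topology. For non-transitive diffeomorphisms we make no claim about the action of a commuting homeomorphism on aperiodic classes or on the wandering set.

\subsection{Comments on the proof}

A commuting homeomorphism permutes each finite set $\Fix(f^N)$. Suppose that almost all of this set accompanies a single periodic orbit. Then the homeomorphism must send this orbit close to a time translate of itself. We arrange that the orbit spends two very long stretches of time following two prescribed homoclinic orbits. These stretches can be recognized whatever the modulus of continuity of the homeomorphism, and so they determine the translation.

The creation of very many periodic points from a non-hyperbolic one is the mechanism behind the super-exponential growth results of Kaloshin \cite{Ka} and of Bonatti, D\'iaz and Fisher \cite{BDF}. Transferring the exponents of a periodic orbit to orbits with other itineraries is a technique of \cite{BDP,ABCDW,ABC}. Recognizable stretches of orbit play the role that markers play in symbolic dynamics \cite{He,BLR}. The new step is to combine these tools with a counting argument that constrains all continuous symmetries at once. We also rely on Wang's theorem \cite{Wa} on weak periodic orbits.

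\subsection*{Organization of the paper}\mbox{}

\smallskip

\noindent $\bullet$ Section~\ref{s.prelim} states the generic properties and the elementary perturbations that we use.

\smallskip

\noindent $\bullet$ Section~\ref{s.crowded} introduces crowded tubes and constructs them near non-hyperbolic periodic orbits.

\smallskip

\noindent $\bullet$ Section~\ref{s.weak} treats weak periodic orbits and shows that an orbit that follows one of them for a long time can be made non-hyperbolic.

\smallskip

\noindent $\bullet$ Section~\ref{s.marked} proves that generic diffeomorphisms have crowded tubes with prescribed markers (Proposition~\ref{p.marked}).

\smallskip

\noindent $\bullet$ Section~\ref{s.rigidity} deduces the theorems and closes with examples.

\section{Generic properties and local perturbations}\label{s.prelim}

\subsection{Generic properties}\label{ss.generic}

The following facts are known.

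\begin{enumerate}
\item[(G1)] For generic $f\in\cD$ and every $N\ge1$, all the fixed points of $f^N$ are non-degenerate, hence finite in number. For generic $f\in\diff$ all periodic points are hyperbolic. This is the Kupka--Smale theorem, and \cite{Rob} in the conservative case.

\item[(G2)] For generic $f\in\diff$, a homoclinic class is the homoclinic class of each of its periodic points, and two periodic orbits of the class with the same index are homoclinically related. If $f$ is transitive, then $M$ is a homoclinic class. See \cite{BC} and \cite[Section~2]{ABCDW}.

\item[(G3)] For generic $f\in\diffv$, the homoclinic class of every hyperbolic periodic point is $M$, and two hyperbolic periodic orbits with the same index are homoclinically related. These are consequences of the conservative connecting lemmas, see \cite{BC,ArBC}.

\item[(G4)] For generic $f\in\diff$, every non-hyperbolic homoclinic class contains periodic orbits having an exponent arbitrarily close to $0$, see \cite{Wa}.
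\end{enumerate}

We also need the following result.

\begin{lemm}[\cite{AC}, and \cite{Ne} for surfaces]\label{l.star}
Every $f\in\diffv$ that is not Anosov is a limit in $\diffv$ of diffeomorphisms having a non-hyperbolic periodic point.
\end{lemm}

From hyperbolic theory we use the shadowing lemma and the spectral decomposition \cite{Bo}. We also use that finitely many homoclinically related periodic orbits, together with finitely many transverse homoclinic orbits of one of them, lie in a basic set contained in their homoclinic class.

If $\La$ is a non-trivial basic set containing the orbit of $p$, the spectral decomposition shows that the sets $\cH(f^ip)\cap\La$ have dense union in $\La$. Hence, when $H(p)$ is not reduced to the orbit of $p$,
\begin{equation}\label{e.pieces}
H(p)=\bigcup_{i=0}^{\pi(p)-1}\overline{\cH(f^ip)},
\end{equation}
and $\cH(p)$ meets infinitely many orbits.

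\subsection{Local perturbations}

Fix a finite atlas of $M$. In the conservative case we take charts that send the volume to Lebesgue measure.

\begin{lemm}\label{l.local}
For every neighborhood $\cN$ of the identity in $\cD$ there is $\varepsilon>0$ with the following properties.
\begin{enumerate}
\item[(a)] Let $F$ be a finite set and $O$ a neighborhood of $F$. For $x\in F$ let $R_x$ be an automorphism of $T_xM$ with $\|R_x-I\|<\varepsilon$, of determinant $1$ in the conservative case. Then some $\varphi\in\cN$, compactly supported in $O$, satisfies $\varphi(x)=x$ and $D\varphi(x)=R_x$ for all $x\in F$.
\item[(b)] Let $B(v_j,r)$ be finitely many disjoint balls in the charts, and let $u_j$ be points with $|u_j-v_j|<\varepsilon r$. Then some $\varphi\in\cN$, compactly supported in the union of these balls, coincides near each $u_j$ with the translation by $v_j-u_j$.
\end{enumerate}
\end{lemm}

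Item (a) is Franks' lemma \cite{Fr}; its conservative version is in \cite{BDP}. For item (b), take the time-one map of a divergence-free vector field that equals $v_j-u_j$ on $B(v_j,r/2)$, is compactly supported in the balls, and has derivative $O(|v_j-u_j|/r)$.

\section{Crowded tubes}\label{s.crowded}

\begin{defi}[Crowded tube]\label{d.crowded}
A \emph{tube of length $n$} is a family $\cA=(A_t)_{t\in\ZZ/n\ZZ}$ of open subsets of $M$. For $g\in\cD$ and $c\in\ZZ/n\ZZ$ set
$$
X_c(g)=\{x\in M : g^tx\in A_{t+c}\ \text{for all } t\in\ZZ\}.
$$
Given $m\ge1$, the tube is \emph{$m$-crowded} for $g$ if there is a positive multiple $N$ of $n$ such that
\begin{equation}\label{e.crowded}
\#\Big(\Fix(g^{mN})\setminus\bigcup_c X_c(g)\Big)<\#\big(\Fix(g^N)\cap X_0(g)\big),
\end{equation}
the left-hand side being finite.
\end{defi}

We first replicate a periodic orbit.

\begin{lemm}[Replication]\label{l.replicate}
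Let $y$ be a periodic point of $g\in\cD$, of least period $n$, and put $A=Dg^n(y)$. Assume that there are $v\ne0$ and $k\ge1$ with $A^kv=v$, and take $k$ minimal for this vector $v$. Let $K\ge1$.

Then there are diffeomorphisms $g_r\in\cD$, defined for small $r>0$, and points $x_1,\dots,x_K$ depending on $r$, which have least period $nk$ and distinct orbits for $g_r$. As $r\to0$ we have $g_r\to g$, $x_j\to y$ and, in a chart, $Dg_r^{nk}(x_j)\to A^k$.
\end{lemm}

\begin{proof}
Work in a chart centered at $y$ and put $x_j=jrv$. For $1\le i\le k$,
$$
g^{ni}(x_j)=jrA^iv+o(r).
$$
If $A^iv=cv$ with $c>0$, then $c^k=1$ and so $A^iv=v$. By the minimality of $k$, none of the vectors $A^iv$ with $1\le i<k$ is a positive multiple of $v$.

Hence there is $\kappa>0$ such that, for small $r$, the balls $B(x_j,\kappa r)$ are pairwise disjoint and contain none of the points $g^{ni}(x_{j'})$ with $1\le i<k$ and $1\le j'\le K$. Nor do they contain the points $g^t(x_{j'})$ with $0<t<nk$ and $n\nmid t$, since these are close to other points of the orbit of $y$.

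We have $g^{nk}(x_j)=x_j+o(r)$. Lemma~\ref{l.local}(b) gives $\varphi_r$, supported in these balls and tending to the identity, which translates a neighborhood of $g^{nk}(x_j)$ onto a neighborhood of $x_j$. Then $g_r=\varphi_r\circ g$ has the required properties.
\end{proof}

\begin{rema}\label{r.root}
If $A=Dg^n(y)$ has an eigenvalue of modulus one, then an arbitrarily small perturbation preserving the orbit of $y$ puts us in the setting of Lemma~\ref{l.replicate}. There is nothing to do if this eigenvalue is real. Otherwise $A$ is conjugate to a rotation on some invariant plane. We adjust the angle to a rational multiple of $2\pi$ by Lemma~\ref{l.local}(a), using a linear map that is the identity on a complement of the plane.
\end{rema}

The next proposition compares the number of copies with the number of periodic points elsewhere. The latter must be bounded before the copies are created.

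\begin{prop}\label{p.crowded}
Let $y$ be a periodic point of $g\in\cD$, of least period $n$, such that $Dg^n(y)$ has an eigenvalue of modulus one. Let $\cA$ be a tube of length $n$ with $g^ty\in A_t$ for all $t$, and let $m\ge1$. Then every neighborhood of $g$ in $\cD$ contains a non-empty open set of diffeomorphisms for which $\cA$ is $m$-crowded.
\end{prop}

\begin{proof}
By Remark~\ref{r.root} we may assume that the hypothesis of Lemma~\ref{l.replicate} holds, with some integer $k$. Put $N=nk$ and let $\gamma$ be the orbit of $y$.

\smallskip

\noindent\emph{Step I: Localization.} By continuity there are a neighborhood $\cU$ of $g$ and an open neighborhood $O$ of $\gamma$ with the following property. For each $x\in O$ there is $c$ such that $(g')^tx\in A_{t+c}$ for all $g'\in\cU$ and $0\le t<mN$.

Since $n$ divides $mN$, a fixed point of $(g')^{mN}$ whose orbit meets $O$ belongs to some $X_c(g')$. The set on the left of \eqref{e.crowded} is therefore contained in
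$$
S(g')=\{x\in\Fix((g')^{mN}) : \text{the $g'$-orbit of $x$ avoids } O\}.
$$

\noindent\emph{Step II: Bounding the other periodic points.} By (G1), choose $g_1$ close to $g$ such that all the fixed points of $g_1^{mN}$ are non-degenerate. By Lemma~\ref{l.local}, there are $\varphi,\psi\in\cD$, compactly supported in $O$, such that $g_2=\varphi\circ g_1\circ\psi$ has the same values and the same derivatives as $g$ at the points of $\gamma$. Since $\gamma$ and $O$ are fixed, $\varphi$ and $\psi$ can be taken as close to the identity as we wish when $g_1$ is close enough to $g$.

The maps $g_1$ and $g_2$ have the same orbits avoiding $O$, and they coincide near these orbits. Thus $S(g_2)=S(g_1)$ is a finite set of non-degenerate fixed points of $g_2^{mN}$. Let $K_0$ be its cardinality.

As $O$ is open, every limit of points of $S(g')$, as $g'\to g_2$, belongs to $S(g_2)$. Near a non-degenerate fixed point of $g_2^{mN}$, the map $(g')^{mN}$ has only one fixed point. Hence $\#S(g')\le K_0$ for all $g'$ in a neighborhood $\cU'\subset\cU$ of $g_2$.

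\smallskip

\noindent\emph{Step III: Filling the tube.} Apply Lemma~\ref{l.replicate} to $g_2$ with $K=K_0+1$. For small $r$ we get a diffeomorphism in $\cU'$ with $K_0+1$ periodic points of period $N$ in $X_0$. By Lemma~\ref{l.local}(a) we can make them non-degenerate without moving their orbits. They then persist under small perturbations, and they remain in $X_0$ because the sets $A_t$ are open. This gives \eqref{e.crowded} on a non-empty open subset of $\cU'$.
\end{proof}

\section{Weak periodic orbits}\label{s.weak}

\subsection{Existence}

\begin{defi}[Weakly related saddle]
A saddle $p$ of $f$ is \emph{weakly related} if, for every $\eta>0$, its orbit is homoclinically related to a periodic orbit having an exponent in $(-\eta,\eta)$.
\end{defi}

\begin{lemm}\label{l.exists}
For generic $f\in\diff$, every non-hyperbolic homoclinic class is the class of a weakly related saddle. For generic $f\in\diffv$ that is not Anosov, $M$ is the class of a weakly related saddle.
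\end{lemm}

\begin{proof}
There are only finitely many indices. The first assertion thus follows from (G4) and (G2), by choosing $p$ in the class with an index for which arbitrarily small exponents occur.

In the same way, by (G3), the second assertion follows once we find hyperbolic periodic orbits with an exponent arbitrarily close to $0$. For $i\ge1$, the diffeomorphisms having a hyperbolic periodic orbit with an exponent in $(-1/i,1/i)$ form an open subset of $\diffv$. A generic $f$ lies on the boundary of none of these sets. So it is enough to show that every non-Anosov $f$ lies in their closures.

By Lemma~\ref{l.star}, Remark~\ref{r.root} and Lemma~\ref{l.replicate}, we can approximate $f$ by diffeomorphisms having a periodic point whose return derivative is arbitrarily close to a matrix with eigenvalue $1$ and determinant $\pm1$. Such a matrix is a limit of hyperbolic matrices with the same determinant. Indeed, put it in real block triangular form, with diagonal blocks of size one or two. There are at least two blocks, since one of them is $(1)$ and $d\geq 2$. Multiply the blocks by positive factors close to $1$, keeping the determinant and moving every eigenvalue off the unit circle. Lemma~\ref{l.local}(a) now gives a hyperbolic periodic orbit with an exponent as small as we wish.
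\end{proof}

\subsection{Orbits that follow a weak orbit}

We need two facts of linear algebra. The spectral radius of a matrix $A$ is denoted by $\varrho(A)$.

\begin{lemm}\label{l.linear}\mbox{}
\begin{enumerate}
\item[(a)] Let $A\in GL(s,\RR)$ and $\kappa>0$. There are $C>0$ and a neighborhood of $A$ such that every product of $k$ matrices from this neighborhood has norm at least $C^{-1}(\varrho(A)e^{-\kappa})^k$.
\item[(b)] There is $c_s>0$ with the following property. For every endomorphism $B$ of an $s$-dimensional Euclidean space and every $\varepsilon\in(0,1]$, there are orthogonal vectors $u,v$ with $|u||v|\le\varepsilon$ such that the map $R(x)=x+\langle x,v\rangle u$ satisfies $\varrho(BR)\ge c_s\,\varepsilon\,\|B\|$.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) Write $\RR^s=F\oplus G$, where $F$ corresponds to the eigenvalues of modulus $\varrho(A)$ and $G$ to the others. Choose norms and numbers $\varrho_2<\varrho_1$, with $\varrho_1>\varrho(A)e^{-\kappa}$, such that $|Ax|\ge\varrho_1|x|$ on $F$ and $|Ax|\le\varrho_2|x|$ on $G$. A matrix close to $A$ preserves the cone $\{|x_G|\le|x_F|\}$. On this cone it multiplies $|x_F|$ by at least $\varrho(A)e^{-\kappa}$.

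(b) Let $\mu(B)$ be the maximum of $|\langle Be,e'\rangle|$ over orthonormal pairs $e,e'$, with $\mu=0$ if $s=1$. If $\mu(B)=0$ then $B$ is scalar. Hence $|\tr B|+\mu(B)$ is a norm, and it is at least $c\|B\|$ for some $c=c(s)>0$. Take $u=\pm\varepsilon e$ and $v=e'$ for a maximizing pair, or $u=v=0$ if $s=1$. Since $\tr(BR)=\tr B+\langle Bu,v\rangle$, one choice of sign gives
$$
|\tr(BR)|=|\tr B|+\varepsilon\mu(B)\ge c\,\varepsilon\|B\|.
$$
Finally, $\varrho(BR)\ge|\tr(BR)|/s$.
\end{proof}

\begin{prop}\label{p.neutral}
For every $f\in\cD$ and every neighborhood $\cU$ of $f$ there is $\eta>0$ with the following property.

Let $\La$ be a basic set of saddle type and let $w\in\La$ be a periodic point with an exponent in $(-\eta,\eta)$. Then there is $\rho_0>0$ such that for every $T\ge0$ there is $k_0$ for which the following holds. Suppose that $k\ge k_0$ and that $y\in\La$ is a periodic point of least period $n$ such that
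\begin{itemize}
\item $0\le n-k\pi(w)\le T$, and
\item $\dist(f^{i\pi(w)}y,w)<\rho_0$ for $i=0,\dots,k$.
\end{itemize}
Then some $g\in\cU$ coincides with $f$ on the orbit of $y$ and is such that $Dg^n(y)$ has an eigenvalue of modulus one.
\end{prop}

\begin{proof}
Assume that the small exponent of $w$ is negative. The other case follows by applying the argument to $f^{-1}$. Let $\varepsilon\le1$ be given by Lemma~\ref{l.local} for a neighborhood $\cN$ of the identity such that $f\circ\cN\subset\cU$.

Let $s$ be the dimension of the stable bundle $E^s$ of $\La$. For $x\in\La$ and $\sigma\in\RR$, let $S_x^\sigma$ act as $e^\sigma$ on $E^s(x)$ and as $e^{-\sigma s/(d-s)}$ on its orthogonal complement. This map has determinant $1$. Choose $\eta$, depending only on $\varepsilon$ and $d$, so that $\|S^\sigma_x-I\|<\varepsilon/4$ for $0\le\sigma\le3\eta$.

The restriction of $Df^{\pi(w)}(w)$ to $E^s(w)$ has spectral radius larger than $e^{-\eta\pi(w)}$. The bundle $E^s$ is continuous on $\La$, so we may trivialize it near $w$. Lemma~\ref{l.linear}(a), with $\kappa=\eta\pi(w)$, provides $\rho_0$ such that $B=Df^n|_{E^s(y)}$ satisfies
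$$
\|B\|\ge C_T^{-1}e^{-2\eta n}.
$$
The constant $C_T$ also accounts for the at most $T$ remaining iterates, and it does not depend on $k$ or $y$.

Apply Lemma~\ref{l.linear}(b) with $\varepsilon/4$ to get vectors $u,v\in E^s(y)$. For $\theta\in[0,1]$ put $R^\theta(x)=x+\theta\langle x,v\rangle u$ on $T_yM$. These maps preserve $E^s(y)$ and have determinant $1$. If $k$ is large, then
$$
\varrho\big(BR^1|_{E^s(y)}\big)\ge e^{-3\eta n}.
$$

Precompose $Df$ with $S_x^{3\eta\theta}$ at each point $x\ne y$ of the orbit of $y$, and with $S_y^{3\eta\theta}R^\theta$ at $y$. The resulting return map preserves $E^s(y)$ and acts on it as $e^{3\eta\theta n}BR^\theta$. The spectral radius of this map is less than $1$ for $\theta=0$ and at least $1$ for $\theta=1$. It therefore equals $1$ for some $\theta$. The linear maps that we inserted are $\varepsilon$-close to the identity and have determinant $1$, so Lemma~\ref{l.local}(a) gives the diffeomorphism $g$.
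\end{proof}

\section{Crowded tubes with markers}\label{s.marked}

Fix a countable basis $\cB$ of the topology of $M$ that is closed under finite unions.

\begin{defi}[Template]\label{d.template}
A \emph{template} $\tau$ consists of an integer $m\ge1$ and of the following elements of $\cB$:
\begin{itemize}
\item a set $\Omega$ and sets $E_1,\dots,E_m$,
\item two sequences $(V_t)_{t\in\ZZ}$ and $(V'_t)_{t\in\ZZ}$, each of which coincides with a periodic sequence for large $|t|$.
\end{itemize}
A tube $\cA$ of length $n$ \emph{fits} $\tau$ if all the sets $A_t$ lie in $\Omega$ and there are integers $\ell,L\ge1$ such that
\begin{enumerate}
\item[(T1)] $m$ divides $L$, $L\ge m\ell$, and $n\ge mL$,
\item[(T2)] $A_t\subset V_t$ and $A_{2L+t}\subset V'_t$ for $-L\le t<L$,
\item[(T3)] for each $i\le m$, every interval $[t_0,t_0+\ell]\subset[3L,n-L]$ with $t_0\in\ZZ$ contains an integer $t$ such that $A_t\cap E_i=\emptyset$.
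\end{enumerate}
\end{defi}

Condition (T2) places two \emph{markers}, centered at the times $0$ and $2L$. Condition (T3) says that, away from the markers, the tube never stays for long in one of the sets $E_i$.

There are countably many templates. Let $\cO_\tau$ be the interior of the set of $g\in\cD$ for which some tube fitting $\tau$ is $m$-crowded. Let $\cR\subset\cD$ be the residual set of diffeomorphisms that satisfy (G1) and belong to the boundary of no $\cO_\tau$.

For $f\in\cR$, enumerate the locally maximal periodic orbits as $Q_1,Q_2,\dots$. For each $i$ fix a neighborhood $E_i\in\cB$ of $Q_i$ whose closure contains no other full orbit. It is important that $E_i$ is chosen once and for all, independently of $m$.

\begin{prop}\label{p.marked}
Let $f\in\cR$, let $p$ be a weakly related saddle of $f$, and let $z,z'\in\cH(p)$, not necessarily distinct. Let $\Omega\in\cB$ be a neighborhood of $H(p)$ and let $m$ be a positive multiple of $\pi(p)$.

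Then $f$ has an $m$-crowded tube fitting a template with the data $m$, $\Omega$, $E_1,\dots,E_m$, in which $V_t$ and $V'_t$ have diameter less than $1/m$ and contain $f^tz$ and $f^tz'$, respectively, for every $t\in\ZZ$.
\end{prop}

\begin{proof}
The orbits of $z$ and $z'$ are asymptotic to the orbit of $p$ in both directions. So we can choose the sets $V_t,V'_t\in\cB$ of diameter less than $1/m$, depending only on $t$ modulo $\pi(p)$ for large $|t|$, and containing balls of a common radius centered at $f^tz$ and $f^tz'$. This defines a template $\tau$. As $f\in\cR$, it is enough to prove that every open neighborhood $\cU$ of $f$ meets $\cO_\tau$.

\smallskip

\noindent\emph{Step I: Choice of a weak orbit.} Let $\eta$ be given by Proposition~\ref{p.neutral}. Choose a periodic orbit $W$ that is homoclinically related to the orbit $P$ of $p$, has an exponent in $(-\eta,\eta)$, and differs from $P,Q_1,\dots,Q_m$. Fix $w\in W$ and a basic set $\La\subset H(p)$ containing $p,w,z,z'$. Proposition~\ref{p.neutral} provides a constant $\rho_0$.

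The orbit $W$ is not contained in the closure of any $E_i$ with $i\le m$. Hence we can choose $\rho\in(0,\rho_0)$ such that
\begin{itemize}
\item $B(f^tz,2\rho)\subset V_t$ and $B(f^tz',2\rho)\subset V'_t$ for all $t$,
\item the $2\rho$-neighborhood of $\La$ lies in $\Omega$,
\item for each $i\le m$, some point of $W$ is at distance more than $2\rho$ from $E_i$,
\item $\dist(P,W)>2\rho$.
\end{itemize}
Let $\beta>0$ be such that every $n$-periodic $\beta$-pseudo-orbit in $\La$ is $\rho$-shadowed by the orbit of a point of $\La\cap\Fix(f^n)$.

\smallskip

\noindent\emph{Step II: The itinerary.} Choose $\beta/2$-pseudo-orbits in $\La$ from $p$ to $w$ and from $w$ to $p$, both of length at most some $T_1$. Put $\ell=2T_1+2\pi(w)$. Choose a multiple $L\ge m\ell$ of $m$ so large that $f^{\pm L}z$ and $f^{\pm L}z'$ are $\beta/2$-close to $p$. This is possible because $\pi(p)$ divides $m$.

For $k\ge1$ define a periodic $\beta$-pseudo-orbit $(\xi_t)$ as follows:
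\begin{itemize}
\item $\xi_t=f^tz$ for $-L\le t<L$,
\item $\xi_t=f^{t-2L}z'$ for $L\le t<3L$,
\item from time $3L$ on, it follows the chosen path from $p$ to $w$, turns $k$ times around $W$, and follows the chosen path from $w$ to $p$, whose last point is replaced by $f^{-L}z$.
\end{itemize}
Its period is $n=k\pi(w)+T$, where $T$ does not depend on $k$. Let $y\in\La\cap\Fix(f^n)$ shadow it.

For large $k$, the least period of $y$ is $n$. Otherwise the least period would be at most $n/2$. The whole orbit of $y$ would then be traversed during the $k$ turns, and so it would lie in the $\rho$-neighborhood of $W$. But it contains a point that is $\rho$-close to $p$.

Put $A_t=B(f^ty,\rho)$. For large $k$ this tube fits $\tau$. Conditions (T1) and (T2) hold by construction. Condition (T3) holds because every interval of length $\ell$ in $[3L,n-L]$ contains a complete turn around $W$.

\smallskip

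\noindent\emph{Step III: The perturbation.} For large $k$, Proposition~\ref{p.neutral} applies to the iterate of $y$ at which the turns around $W$ begin. We get $g\in\cU$ that coincides with $f$ on the orbit of $y$ and for which $Dg^n(y)$ has an eigenvalue of modulus one. By Proposition~\ref{p.crowded}, the tube is $m$-crowded for all the diffeomorphisms in a non-empty open subset of $\cU$. This subset lies in $\cO_\tau$.
\end{proof}

\section{Rigidity}\label{s.rigidity}

The theorems follow from the next proposition. Its proof uses no further perturbation.

\begin{prop}\label{p.rigid}
Let $f\in\cR$ and let $p$ be a weakly related saddle of $f$. Let $Z$ be a compact invariant set containing $H(p)$ and all the periodic orbits lying in some neighborhood of $H(p)$. Let $h\colon Z\to M$ be a continuous injective map satisfying \eqref{e.commute}. Assume that the orbit of the periodic point $h(p)$ is locally maximal.

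Then $a=b$, and there is $j\in\ZZ$ such that $h=f^j$ on $\cH(p)$.
\end{prop}

Note that \eqref{e.commute} and the injectivity of $h$ imply that a point $u\in Z$ is periodic if and only if $h(u)$ is.

\subsection{Proof of Proposition~\ref{p.rigid}}

The orbit of $h(p)$ is one of the orbits $Q_i$. Write $E=E_i$. Choose a neighborhood $\Omega\in\cB$ of $H(p)$ such that all the periodic orbits contained in $\Omega$ lie in $Z$.

Fix $z,z'\in\cH(p)$. Let $m\geq i$ tend to infinity along the common multiples of $a$, $b$ and $\pi(p)$. For each $m$, Proposition~\ref{p.marked} gives an $m$-crowded tube. We denote its data by $A_t,n,N,\ell,L$ and write $X_c=X_c(f)$, omitting the dependence on $m$. By (T1),
\begin{equation}\label{e.scales}
L\to\infty,\qquad \ell/L\to0,\qquad L/n\to0.
\end{equation}

\smallskip

\noindent\emph{Step I: Counting.} The set $\Fix(f^N)\cap X_0$ lies in $Z$, because the orbits of its points lie in $\Omega$. If $x$ belongs to this set, then
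$$
f^{bN}h(x)=h(f^{aN}x)=h(x).
$$
As $b$ divides $m$, the map $h$ sends $\Fix(f^N)\cap X_0$ injectively into $\Fix(f^{mN})$. By \eqref{e.crowded}, there are a point $x_m\in Z\cap X_0$ and a residue $c_m\in\ZZ/n\ZZ$ with
$$
h(x_m)\in X_{c_m}.
$$
Put $x_m'=f^{2L}x_m$. As $a$ divides $L$, we have $h(x'_m)=f^{2Lb/a}h(x_m)$. Therefore
\begin{equation}\label{e.shift}
h(x'_m)\in X_{c'_m},\qquad\text{where } c'_m\equiv c_m+2Lb/a \pmod n.
\end{equation}
By (T2), for $|t|<L$,
\begin{equation}\label{e.follow}
\dist(f^tx_m,f^tz)<1/m\qquad\text{and}\qquad\dist(f^tx'_m,f^tz')<1/m.
\end{equation}

\smallskip

\noindent\emph{Step II: Markers are sent to markers.} The next claim applies to both $(z,x_m,c_m)$ and $(z',x'_m,c'_m)$, along any subsequence.

\begin{clai}\label{cl.marker}
Let $u\in\cH(p)$, and let $u_m\in Z$ satisfy $\dist(f^tu_m,f^tu)<1/m$ for $|t|<L$. Suppose that $h(u_m)\in X_{e_m}$. Then there is an integer $j$ such that, along a subsequence, one of the following holds:
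\begin{itemize}
\item $e_m\equiv j\pmod n$ and $h(u)=f^jz$,
\item $e_m\equiv 2L+j\pmod n$ and $h(u)=f^jz'$.
\end{itemize}
\end{clai}

\begin{proof}
Put $\lambda=|b/a|/2$. Write an integer $t$ as $t=bs+r$ with $0\le r<|b|$. For every $x\in Z$ we have
$$
f^th(x)=f^rh(f^{as}x).
$$
If $|t|\le\lambda L$ and $m$ is large, then $|as|<L$. The uniform continuity of the finitely many maps $f^r\circ h$ gives
\begin{equation}\label{e.close}
\sup_{|t|\le\lambda L}\dist\big(f^th(u_m),f^th(u)\big)\longrightarrow0.
\end{equation}
In the same way, $\dist(f^th(u),f^th(p))\to0$ as $t\to\pm\infty$. Since $E$ is a fixed neighborhood of the orbit of $h(p)$, there is $T_0$, independent of $m$, such that for all large $m$
\begin{equation}\label{e.inE}
f^th(u_m)\in E\qquad\text{whenever } T_0\le|t|\le\lambda L.
\end{equation}

Represent $e_m$ by an integer in $[-L,n-L)$. Suppose that $e_m\ge3L$. Consider the interval
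$$
J=\begin{cases}
[e_m+T_0,\ e_m+T_0+\ell] & \text{if } e_m\le n/2,\\
[e_m-T_0-\ell,\ e_m-T_0] & \text{if } e_m>n/2.
\end{cases}
$$
By \eqref{e.scales}, for large $m$ we have $J\subset[3L,n-L]$ and $T_0+\ell\le\lambda L$. For each integer $t\in J$, the point $f^{t-e_m}h(u_m)$ then lies in $A_t$ and, by \eqref{e.inE}, in $E$. This contradicts (T3). Hence $e_m\in[-L,3L)$ for large $m$.

Assume that $e_m\in[-L,L)$ along a subsequence. Then $h(u_m)\in V_{e_m}$ by (T2), so that
$$
\dist(h(u_m),f^{e_m}z)<1/m.
$$
Since $h(u_m)\to h(u)$, we get $f^{e_m}z\to h(u)$. If the sequence $(e_m)$ were unbounded, $h(u)$ would belong to the orbit of $p$. This is impossible, because $u$ is not periodic. So $e_m$ equals a constant $j$ along a further subsequence, and $h(u)=f^jz$.

If instead $e_m\in[L,3L)$ along a subsequence, the same argument applies to $z'$ and $e_m-2L$.
\end{proof}

\noindent\emph{Step III: Each homoclinic orbit is preserved.} Apply Steps I and II with $z'=z$. Both cases of the claim show that $h(z)$ belongs to the orbit of $z$. As $z$ is not periodic, there is a unique integer $j(z)$ with $h(z)=f^{j(z)}z$. This holds for every $z\in\cH(p)$.

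\smallskip

\noindent\emph{Step IV: The translation is the same on all homoclinic orbits.} Now take $z$ and $z'$ on different orbits. By Step III, only the first case of the claim can occur for $u=z$, and only the second for $u=z'$. Along a subsequence we thus have
$$
c_m\equiv j(z)\qquad\text{and}\qquad c'_m\equiv2L+j(z')\pmod n.
$$
Combined with \eqref{e.shift}, this gives
$$
2L\,(b/a-1)+j(z)-j(z')\equiv0\pmod n.
$$
Since $L/n\to0$, the integer on the left has absolute value less than $n$ for large $m$, and so it vanishes. Since $L\to\infty$, we conclude that $a=b$ and $j(z)=j(z')$.

The set $\cH(p)$ meets more than one orbit, so the function $j$ is constant on it. This proves the proposition. \qed

\subsection{Proof of Theorem~\ref{t.class} and Corollary~\ref{c.class}}

Let $f\in\cR$ satisfy the conclusion of Lemma~\ref{l.exists} and have only hyperbolic periodic points. Then every periodic orbit of $f$ is locally maximal, and $H=H(p)$ for a weakly related saddle $p$.

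Apply Proposition~\ref{p.rigid} to each point $f^ip$. We get $a=b$ and, by continuity, $h=f^{j_i}$ on $\overline{\cH(f^ip)}$ for some integers $j_i$. These sets cover $H$ by \eqref{e.pieces}. If $a=1$, then $h$ commutes with $f$, and the identity $h=f^{j_0}$ passes from $\overline{\cH(p)}$ to all its iterates. This proves the theorem.

In the corollary, item (1) is the case $Z=M$. Item (2) is the case $Z=H$, with $(a,b)=(1,1)$ and with $(a,b)=(1,-1)$. \qed

\subsection{Proof of Theorem~\ref{t.global}}

In the transitive case, $M$ is a homoclinic class by (G2), and it is not hyperbolic since $f$ is not Anosov. So in both cases Lemma~\ref{l.exists} gives a weakly related saddle $p$ with $H(p)=M$.

For each point $q$ of the orbit of $p$, the orbit of $h(q)$ is locally maximal. Indeed, $q$ is a locally maximal fixed point of $f^{a\pi(p)}$, and $h$ conjugates this map to $f^{b\pi(p)}$. Proposition~\ref{p.rigid} with $Z=M$, together with \eqref{e.pieces}, shows that $a=b$ and that $M$ is covered by finitely many of the closed sets
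$$
F_j=\{x\in M : h(x)=f^jx\}.
$$
For $j\ne j'$, the intersection $F_j\cap F_{j'}$ lies in $\Fix(f^{j-j'})$, which is finite by (G1). After removing a finite set, these finitely many $F_j$ therefore form a partition of what remains of $M$ into relatively closed sets. The complement of a finite set in $M$ is connected and dense, because $d\ge2$. Hence $M=F_j$ for some $j$. \qed

\subsection{Proof of Corollary~\ref{c.global}}

If $r^k=f$, then $r$ commutes with $f$, so $r=f^j$. As $f$ has infinite order, $jk=1$. The time-one map of a continuous flow has a square root, so $f$ is not such a map. A conjugacy with $f^{-1}$ would correspond to $(a,b)=(1,-1)$.

Let $G\subset\Homeo$ be a virtually nilpotent group containing $f$, and let $G_0$ be a normal nilpotent subgroup of finite index. Then $G_0$ contains $f^k$ for some $k\ge1$. A non-trivial element of the center of $G_0$ commutes with $f^k$, so it is a non-zero power of $f$. Every element of $G_0$ commutes with this power, and therefore $G_0\subset\langle f\rangle$. Any $h\in G$ now conjugates $f^k$ to a non-zero power of $f$. By Theorem~\ref{t.global}, $h\in\langle f\rangle$. \qed

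\subsection{Examples}\label{ss.examples}

If $M$ carries no Anosov diffeomorphism, Theorem~\ref{t.global} applies to a residual subset of the whole space $\diffv$. For instance, a $C^1$-generic area-preserving diffeomorphism of the two-sphere commutes with no homeomorphism other than its powers. In the dissipative setting, the theorem applies to the open sets of transitive non-Anosov diffeomorphisms constructed in \cite{Mane,BD}.

On tori the hypothesis that $f$ is not Anosov cannot be removed.

\begin{prop}
Let $f$ be a generic volume-preserving, or a generic transitive, $C^1$-diffeomorphism of $\mathbb T^d$, $d\ge2$. Then the topological centralizer of $f$ is trivial if and only if $f$ is not Anosov.
\end{prop}

\begin{proof}
One implication is Theorem~\ref{t.global}. An Anosov diffeomorphism of $\mathbb T^d$ is topologically conjugate to a linear automorphism by the Franks--Manning theorem \cite{Man}. This automorphism commutes with the involution $x\mapsto-x$, which is not one of its powers.
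\end{proof}

\end{document}
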